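\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\up}[1]{\lceil #1\rceil}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}
\title{On the anti-canonical degree of weak $\bQ$-Fano fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

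\begin{abstract}
Let $X$ be a canonical weak $\bQ$-Fano $4$-fold of any Picard number and any Cartier index. We prove the optimal bound $(-K_X)^4\le 3528$ when the image of the anti-canonical map has dimension at least $3$, and the bound $(-K_X)^4<7800$ in general.
\end{abstract}
\maketitle

\section{Introduction}

All varieties are defined over $\bC$, and the terminology is that of \cite{KM}.

A \emph{weak $\bQ$-Fano variety} is a normal projective variety $X$ with $-K_X$ nef and big. Let $\varphi_{-m}$ be the rational map given by $|-mK_X|$. In dimension $3$ the explicit geometry of these varieties is well developed. For canonical singularities the optimal bound $(-K_X)^3\le72$ was proved in \cite{Pro05} in the Gorenstein case, in \cite{JLL} for Picard number one, and in \cite{JZZ} in general. We study the optimal bound in dimension $4$, which is expected to come from the following example.

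\begin{example}\label{ex}
The space $\bP(1,1,12,28,42)$ is a canonical Fano $4$-fold of degree $84^4/(12\cdot28\cdot42)=3528$, and its map $\varphi_{-1}$ is birational.
\end{example}

The bound $3528$ is known for toric $4$-folds \cite{BKN}. Bie and Yu \cite{BY} recently proved it for $\bQ$-factorial Gorenstein canonical Fano $4$-folds of Picard number one. Their proof uses the integrality of intersection numbers on the leaves of a foliation. This fails without the Gorenstein assumption, and that assumption is not preserved by the minimal model program. For arbitrary canonical Fano $4$-folds, Birkar \cite{Bir} gave an explicit but extremely large bound.

Our main result makes no assumption on the Picard number or the Cartier index.

\begin{thm}\label{thm1}
Let $X$ be a canonical weak $\bQ$-Fano $4$-fold with $\dim\varphi_{-1}(X)\ge3$. Then $(-K_X)^4\le3528$.
\end{thm}

\begin{remark}
Theorem~\ref{thm1} is optimal by Example~\ref{ex}. It does not require a Calabi--Yau member of $|-K_X|$. For instance, $\bP(1,1,14,19,35)$ is canonical, has degree greater than $2578$ and has $\varphi_{-1}$ birational, but all its anti-canonical divisors are uniruled.
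\end{remark}

We have not been able to remove the assumption on $\varphi_{-1}$. Without it we prove the following.

\begin{thm}\label{thm2}
Let $X$ be a canonical weak $\bQ$-Fano $4$-fold. Then $(-K_X)^4<7800$. If $(-K_X)^4>3528$, then $X$ has a birational contraction to a $\bQ$-factorial canonical Fano $4$-fold $X'$ of Picard number one with a pencil $|F|$ such that
\[
-K_{X'}\equiv\omega F,\qquad 387<\omega\le859,\qquad (-K_{X'})^3\cdot F<9.1 .
\]
\end{thm}

The starting point is the non-pencil criterion of Jiang and Zou \cite[Theorem~4.2]{JZ22}. Its proof bounds the coefficient of a pencil in $-K_X$ on a $3$-fold by $12$, using the threshold $\frac16$ on surfaces \cite[Theorem~3.3]{JZ21}. A $4$-fold of large degree carries a pencil too, and we need a counterpart of that threshold on its members. They are \emph{$\gamma$-special} in the sense of Definition~\ref{special}, and the main new ingredient is the following inequality.

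\begin{thm}\label{thm3}
If $(Z,L)$ is a $\gamma$-special pair of dimension $3$ and $\gamma<\frac1{32}$, then
\[
L^3\le\max\Big\{1764\,\gamma,\ \frac{9}{(1-\gamma)^2}\Big\}.
\]
\end{thm}

Equality holds for $Z=\bP(1,6,14,21)$, $L=-K_Z$, $\gamma=\frac1{42}$. For toric varieties, inequalities of this kind come from Minkowski's convex body theorem, by a method of Hensley and Pikhurko made sharp in \cite{AKN}. In general there is no lattice to work with. We fibre an affine $3$-fold by curves, using two regular functions of smallest degree, and apply Minkowski's theorem twice: once along the curves and once on the base.

Section~\ref{sec2} contains preliminaries. Section~\ref{sec3} gives two criteria on fibred surfaces. In Section~\ref{sec4} we construct the fibration and derive the basic inequalities. The main results are proved in Section~\ref{sec5}.

\subsection*{Notation}
\begin{center}\small
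\begin{tabular}{ll}
\hline
$A_{Z,\Delta}(v)$, $A_Z(v)$ & log discrepancies of a divisorial valuation $v$\\
$v(D)$ & the order along $v$ of the pullback of $D$\\
$L\preceq L'$ & $L'-L$ is pseudo-effective on a common resolution\\
$\gamma_0,\gamma_1,\gamma_2$ & the numbers $1,\frac12,\frac16$\\
\hline
\end{tabular}
\end{center}

\section{Preliminaries}\label{sec2}

\subsection{Special pairs}

\begin{definition}\label{special}
Let $Z$ be a normal projective variety of positive dimension, $L$ a nef and big $\bQ$-Cartier $\bQ$-divisor, and $\gamma<1$ a rational number. The pair $(Z,L)$ is \emph{$\gamma$-special} if
\begin{enumerate}
\item $K_W+\pi^*L$ is pseudo-effective for a resolution $\pi\colon W\to Z$, and
\item there is $\Delta\ge0$ such that $K_Z+\Delta$ is $\bQ$-Cartier, $K_Z+\Delta\equiv-(1-\gamma)L$, and $(Z,\Delta)$ is not klt.
\end{enumerate}
\end{definition}

\begin{lem}\label{curve}
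If $(Z,L)$ is $\gamma$-special, then $\gamma>0$. If $\dim Z=1$, then $\gamma\ge\frac12$.
\end{lem}

\begin{proof}
On a $\bQ$-factorial dlt modification $(Z',\Delta')$ \cite[Theorem~10.4]{Fuj} we have $0\ne\Delta'\ge0$, and $K_{Z'}+L\equiv\gamma L-\Delta'$ is pseudo-effective. So $\gamma>0$. If $\dim Z=1$, then $Z=\bP^1$, $\deg L\ge2$ and $(1-\gamma)\deg L\le1$.
\end{proof}

\subsection{Slopes of tangent sheaves}

In this subsection $\Gamma$ is a positive combination of classes of curves which lie in the smooth locus and move in covering families. Harder--Narasimhan slopes with respect to $\Gamma$ are listed in decreasing order, each repeated according to its rank.

The first lemma is \cite[Theorem~3.2]{BY}, which builds on work of Lyu and Zhang. We repeat the argument because we need more general classes $\Gamma$.

\begin{lem}\label{jet}
Let $X$ be a $\bQ$-factorial weak $\bQ$-Fano $4$-fold with $-K_X\cdot\Gamma=1$. If the slopes $\lambda_i$ of $T_X$ are positive, then $(-K_X)^4\le(5/4)^4/(\lambda_1\lambda_2\lambda_3\lambda_4)$.
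\end{lem}

\begin{proof}
Let $m$ be divisible and $P=h^0(-mK_X)$. Filter $H^0(-mK_X)\otimes\OO$ by the kernels of the jet maps. The $j$-th quotient embeds in $\operatorname{Sym}^j\Omega^1(-mK_X)$. By the tensor product theorem \cite{GKP}, the slopes of this sheaf are $m-\sum a_i\lambda_i$ with $a\in\mathbb Z_{\ge0}^4$ and $\sum a_i=j$. The degrees of the quotients add up to $0$. So the mean of the $P$ smallest numbers $\sum a_i\lambda_i$ is at most $m$. As $m\to\infty$, this mean is asymptotic to $\frac45(4!\,P\prod\lambda_i)^{1/4}$.
\end{proof}

\begin{lem}\label{leaf}
Let $Y\to T$ be a $\bQ$-factorial canonical Mori fibre space with general fibre $G$ of dimension $k$. Let $\Gamma$ be the class of a complete intersection curve in $G$, scaled so that $-K_Y\cdot\Gamma=1$. Let $\lambda_1,\dots,\lambda_k$ be the slopes of $T_{Y/T}$. Then $\lambda_k>0$. If $\lambda_j>\lambda_{j+1}$, then the Harder--Narasimhan term of rank $j$ is an algebraically integrable foliation. The normalized closure $Z$ of its general leaf, with $-K_Y|_Z$, is $(\lambda_{j+1}+\dots+\lambda_k)$-special.
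\end{lem}

\begin{proof}
Suppose $\lambda_j>\max\{0,\lambda_{j+1}\}$ and put $\gamma=\sum_{i>j}\lambda_i$. The term $\cF$ of rank $j$ is an algebraically integrable foliation by \cite{CP}, and $-K_{\cF}|_G\equiv-(1-\gamma)K_G$ is ample. By \cite[\S5]{AD13} and \cite[\S3]{AD14}, $K_\cF|_Z\sim_\bQ K_Z+\Delta$ with $\Delta\ge0$, and this log leaf is not klt. On a resolution $Y'$ of the family of leaves, $K_{Y'}-K_Y$ is effective because $Y$ is canonical. Restricting to a general leaf gives Definition~\ref{special}(1). So $\gamma>0$ by Lemma~\ref{curve}. If $\lambda_k\le0$, then taking $j$ to be the number of positive slopes would give $\gamma\le0$.
\end{proof}

\subsection{Auxiliary results}

\begin{prop}\label{known}\leavevmode
\begin{enumerate}
\item Let $M$ be a nef $\bQ$-divisor on a smooth projective surface $S$ with $M^2>9$. If $M\cdot C\ge3$ for all curves $C$ through a very general point, then $|K_S+\up M|$ is birational \cite[Lemma~3.6 with $\beta=9$]{JZ22}.
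\item On a smooth weak del Pezzo surface, if $-K\sim_\bQ aC+B$ with $C\ne0$ integral and movable and $B\ge0$, then $a\le4$ \cite[Lemma~4.4]{JZ22}.
\item A $\bQ$-Gorenstein $3$-fold all of whose log discrepancies exceed $\frac{12}{13}$ is canonical \cite[Theorem~1.4]{LX}.
\item The $\bQ$-Fano index of a canonical weak $\bQ$-Fano $3$-fold is at most $66$ \cite[Theorem~1.1]{JL}.
\end{enumerate}
\end{prop}

Items (3) and (4) are used only for Theorem~\ref{thm2}.

\section{Two criteria on fibred surfaces}\label{sec3}

\subsection{Surfaces with few adjoint sections}

Let $S$ be a smooth projective surface, $M$ a nef and big $\bQ$-divisor, and $C$ a general fibre, of genus $g$, of a fibration with connected fibres. Let $\tau=\sup\{t\mid M-tC\text{ is big}\}$. For $0\le t<\tau$ let $P_t$ be the positive part of $M-tC$, and put $f(t)=P_t\cdot C$. The function $f$ is positive, concave and non-increasing, and by \cite[Theorem~6.4]{LM},
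\[
f(0)=M\cdot C,\qquad M^2=2\int_0^\tau f(t)\,dt .
\]

\begin{lem}\label{sections}
For an integer $0<j<\tau$ we have $h^0(K_S+\up M)\ge j\,(g-1+\up{f(j)})$.
\end{lem}

\begin{proof}
Take general fibres $C_i$ and the Zariski decomposition $M-\sum_{i=1}^jC_i=P+N$. Then $H^1(K_S+\up P)=0$ by \cite{Sak}. So the sections of $K_S+\sum C_i+\up P\le K_S+\up M$ surject onto $\bigoplus H^0(K_{C_i}+\up P|_{C_i})$.
\end{proof}

\begin{lem}\label{nine}
Let $D$ be nef and big on $S$ with $K_S+D$ pseudo-effective. If $c\ge\frac34$ is rational and $h^0(K_S+\up{cD})\le1$, then $c^2D^2\le9$.
\end{lem}

\begin{proof}
Put $M=cD$ and suppose $M^2>9$. By Proposition~\ref{known}(1), $S$ is covered by curves $C$ with $M\cdot C<3$. The Hodge index theorem gives $C^2=0$, so they are the fibres of a fibration. We show that $\int f\le\frac92$, which is a contradiction.

This is clear if $\tau\le1$. Otherwise $f(1)\le2$ by Lemma~\ref{sections}, so $f(t)\le\min\{3,\,2+m(1-t)\}$ for some $m\ge0$. If $\tau\le2$, this gives $\int f\le4$.

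If $\tau>2$, then Lemma~\ref{sections} gives $g=0$ and $b:=f(2)\le1$. Hence $f(0)\ge2c\ge\frac32$, and $a:=f(1)\in[\frac34+\frac b2,2]$. By concavity,
\[
\int f\le2a+\frac{b^2}{2(a-b)}.
\]
The right side is convex in $a$ and is at most $\frac92$ at both ends of the interval.
\end{proof}

\subsection{Singular fibres}

Let $S\to T$ be a projective morphism with connected fibres from a smooth surface to a smooth curve. Let $L$ be a relatively nef $\bQ$-divisor with $K_S+L\equiv_TA$ for some $\bQ$-divisor $A\ge0$. Let $C$ be a general fibre, of genus $g$, and assume $\ell=L\cdot C>0$. Fix a fibre $S_o$ and put
\[
a=\min_F\frac{1+\operatorname{mult}_FA}{\operatorname{mult}_FS_o},
\]
where $F$ runs over its components. The case $g=0$, $\ell=2$ below is close to the main theorem of \cite{HJL}.

\begin{thm}\label{dirichlet}
If $g=0$, then $a\ge1/\ell$. In general, suppose that on some smooth birational model the fibre has normal crossings and multiplicities at most $\mu$. Then either $a\ge\min\{1/\ell,1/\mu\}$, or that fibre has a node whose branches have multiplicities $m_1,m_2$ with
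\begin{equation}\label{node}
\Big(\sqrt{m_2(1-am_1)}+\sqrt{m_1(1-am_2)}\Big)^2\le\ell .
\end{equation}
\end{thm}

\begin{proof}
Add a small general horizontal ample divisor to $L$ and $A$; it suffices to treat this case and pass to the limit. So we may take $L$ effective, horizontal and general, with small coefficients. Then $h(v):=A_{S,L-A}(v)\ge1$ for all divisorial $v$ over $S_o$. On every smooth model $S'$ over $T$ we have
\[
h(v)=A_{S'}(v)+v(A')-v(L'),
\]
with $A'\ge0$ and $L'$ the birational transform of $L$. Let $v_0$ minimize $h(v)/v(S_o)$. We may replace $a$ by this minimum. Let $S_0$ be the given model, or a $\bP^1$-bundle for the first assertion. If $v_0$ is a curve on $S_0$ we are done. Otherwise consider the blow-ups of $S_0$ that produce $v_0$.

\smallskip
\textbf{Case 1.} Some centre is a smooth point of the reduced fibre.

Take the last such point, and let $b$ be the multiplicity of the component $\{z_1=0\}$ through it. Then $v_0$ is proportional to the monomial valuation $v_{\theta_0}$, where $v_\theta(z_1)=1$, $v_\theta(z_2)=\theta$ and $0<\theta_0\le1$. Put $\lambda=\ell/b$ and
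\[
h(\theta)=1+\theta+v_\theta(A')-v_\theta(L')\qquad(0\le\theta\le1).
\]
The functions $v_\theta(A')$ and $v_\theta(L')$ are concave and non-decreasing, and the second has slopes at most $\lambda$. Hence
\[
h(\theta)\le\hat h(\theta):=ab+\max\{a_+(\theta-\theta_0),\ a_-(\theta_0-\theta)\}
\]
with $a_+\ge1$ and $a_++a_-=\lambda$. Minimality gives $a_-\ge0$.

Suppose $a<1/\ell$. The linear forms $kab+a_+(p-k\theta_0)$ and $kab-a_-(p-k\theta_0)$ in $(k,p)$ have determinant $\pm ab\lambda=\pm a\ell$. By Minkowski's theorem, both have absolute value less than $1$ at some non-zero integer point. As $a_+\ge1$, we have $k\ne0$, say $k>0$. Then $k\hat h(p/k)<1$. If $p/k\in[0,1]$, this contradicts $h(v)\ge1$. Otherwise $\hat h<1$ at the endpoint of $[0,1]$ nearest to $p/k$, which is again a contradiction.

\smallskip
\textbf{Case 2.} $v_0$ is monomial at a node of the fibre of $S_0$.

The monomial valuations with $v(S_o)=1$ have weights $(\frac1{m_1}-m_2t,\,m_1t)$, where $0\le t\le\frac1{m_1m_2}$. As a function of $t$, $v(L')$ is concave. Its total change of slope is at most the local intersection number of $L'$ with the fibre, hence at most $\ell$. As in Case~1, $h$ is bounded above by a V-shaped function with minimum $a$ at $v_0$, whose two slopes satisfy $a_1+a_2\le\ell$. Let $d_1,d_2$ be the distances from $v_0$ to the endpoints. Then $1/m_i\le a+a_id_i$ and $d_1+d_2=\frac1{m_1m_2}$. If $a<1/\mu$, then \eqref{node} follows from the Cauchy--Schwarz inequality.
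\end{proof}

\begin{cor}\label{usage}\leavevmode
\begin{enumerate}
\item If $\mu\ge\ell$ in Theorem~\ref{dirichlet}, then $a\ge1/(\mu+\ell/2)$.
\item If $g\ge2$, one can take $\mu=6g$. If $g=1$ and $S_o$ is an $m$-fold fibre $(m\ge1)$, one can take $\mu=\max\{6,m\}$.
\item Let $g=1$. If $m\le5$, then $a\ge\frac19$ for $\ell\le\frac{25}3$, and $a\ge\frac1{12}$ for $\ell\le9.3$. If $m\ge6$, then $a\ge\min\{\frac1\ell,\frac1m-\frac{\ell}{4m^2}\}$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) After blowing up nodes, we may assume $m_1+m_2>\mu$ at every node. Put $u_i=am_i$. Then \eqref{node} gives $a\ell\ge\min\{u_1+u_2,\,2-u_1-u_2\}$. Since $u_1+u_2>a\ell$, we get $a\ell\ge2-2a\mu$.

(2) For $g=1$ use Kodaira's list. For $g\ge2$ take the stable model after a cyclic base change, and insert a $\bP^1$ at each node whose branches are exchanged. The quotient is toroidal, and its minimal resolution does not increase the largest multiplicity. A component of the quotient has multiplicity $kn$. Here $k$ is the number of components above it, and $n$ is the order of the cyclic group induced on one of them, say of genus $g'$.

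If $g'\ge2$, or if $g'=1$ and the group has a fixed point, then $n\le4g'+2$ and $kg'\le g$. For an inserted curve, $n=2$ and $k\le3g-3$. In the remaining cases the group has a free orbit among the branches at nodes, so $kn\le6g-6$.

(3) For $m\ge6$ use \eqref{node} with $m_1=m_2=m$. For $m\le5$, blow up nodes until $m_i\le6$ and $m_1+m_2\ge7$. The pair $(6,6)$ does not occur. Among the other pairs, the left side of \eqref{node} at $a=\frac19$ and at $a=\frac1{12}$ is smallest for $(6,1)$. Its values there are $\frac{25}3$ and $9.31\ldots$
\end{proof}

\section{A new inequality for special threefolds}\label{sec4}

\subsection{A structure theorem}

\begin{definition}
A \emph{standard model of level $\delta\in(0,1)$} is a projective plt pair $(Y,E)$, with $E$ an ample prime divisor, together with $L=qE$ such that $K_Y+E\equiv-(1-\delta)L$ and
\begin{equation}\label{can}
A_{Y,E}(v)+\delta\,v(L)\ge1\quad\text{for every divisorial valuation }v .
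\end{equation}
\end{definition}

On a resolution $\pi\colon W\to Y$, condition \eqref{can} says that $K_W+\pi^*L\equiv A\ge0$, where the coefficient of $v$ in $A$ is $A_{Y,E}(v)+\delta v(L)-1$.

\begin{prop}\label{model}
Let $(Z,L_Z)$ be $\gamma$-special of dimension $n\ge2$. Let $\delta\in(\gamma,1)$ be rational, and assume that there is no $\delta$-special pair of dimension less than $n$. Then $Z$ is birational to a $\bQ$-factorial standard model $(Y,E,L)$ of level $\delta$ with $\rho(Y)=1$ and $L_Z\preceq L$.
\end{prop}

\begin{proof}
We use the following observation three times. Let $Y\to T$ be a Mori fibre space birational to $Z$, and $E$ a horizontal prime divisor. Suppose $K_Y+E+B+H_Y\equiv0$, where $B\ge0$ and $H_Y$ is the push-forward of a nef divisor $H\succeq(1-\delta)L_Z$. By the negativity lemma, $H\preceq-(K_Y+E)$. So a very general fibre, with the restriction of $-(K_Y+E)/(1-\delta)$, is $\delta$-special. Therefore $T$ is a point.

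\smallskip
\textbf{Step 1.} Take a $\bQ$-factorial dlt modification $(Z',\Delta_1+\Delta_2)$ of $(Z,\Delta)$, where $\Delta_2\ne0$ is the part with coefficients at least $1$. By \cite{BCHM} we can run an MMP for $K_{Z'}+\Delta_1+(1-\gamma)L_Z\equiv-\Delta_2$. It ends with a Mori fibre space on which a component $E$ of $\Delta_2$ is horizontal. We get a klt variety $Y$ with $\rho(Y)=1$ and $(1-\gamma)L_Z\preceq-(K_Y+E)$.

Scale $E$ to its log canonical threshold and apply tie breaking \cite[\S8.7]{Kol}. This gives an lc pair $(Y,\Theta)$ with exactly one lc place $E'$ and with $(1-\delta)L_Z\preceq-(K_Y+\Theta)$. Extract $E'$ if necessary. The result is of Fano type, so we can run a $(-E')$-MMP on it. Adding a general complement shows that the plt property is preserved. By the observation, we obtain a $\bQ$-factorial plt pair, again written $(Y,E)$, with
\[
\rho(Y)=1,\qquad L_Z\preceq L:=qE\equiv-(K_Y+E)/(1-\delta).
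\]

\textbf{Step 2.} Among all such pairs choose one with the fewest divisorial valuations $u$ satisfying $A_Y(u)<1$. We claim that $u(B)\le t\,u(E)$ for every such $u$ and every effective $B\equiv tE$.

Suppose not, and extract $u$ as a divisor $U_1$ on $Y_1\to Y$. The transform of $E$ is numerically a non-negative combination of the pullback and the transform of $B$, with positive weight on the pullback. So it is big. The crepant pullback of $(Y,E)$ is a plt pair with effective boundary. Run a $(-U_1)$-MMP. It contracts neither $U_1$ nor $E$, and $E$ is horizontal at the end. By the observation we obtain another pair $(Y',E)$ as in Step~1. Since the crepant pullback of $(Y,0)$ to $Y_1$ has effective boundary, $A_{Y'}\ge A_Y$. But $A_{Y'}(u)=1$, contradicting the choice of $Y$.

\smallskip
\textbf{Step 3.} The divisor $K_W+\pi^*L$ is pseudo-effective, hence $\bQ$-effective by \cite{BCHM}. Pushing forward gives $0\le B\equiv(\delta q-1)E$ with $A_Y(v)+v(B)\ge1$ for all $v$. In particular $\delta q\ge1$. Thus $A_Y(v)+(\delta q-1)v(E)\ge1$. This is trivial if $A_Y(v)\ge1$, and follows from Step~2 otherwise. It is \eqref{can}.
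\end{proof}

\begin{remark}\label{cover}
In Proposition~\ref{model} the class group of $U=Y\setminus E$ is finite. So there is a finite cover $Y'\to Y$, quasi-\'etale over $U$, on which every divisor of $U$ becomes principal. With the reduced preimage $E'$ of $E$, the pair $(Y',E')$ is plt. As $E'$ is ample, it is connected, hence prime. The left side of \eqref{can} is multiplied by ramification indices. So $Y'$ is a standard model of the same level, and $K_{Y'\setminus E'}\sim0$.
\end{remark}

\subsection{Functions of smallest degree}

\begin{notation}\label{setup}
Let $(Y,E,L)$ be a standard model of level $\delta$ and dimension $n\in\{2,3\}$. Assume that $K_U$ has a generator $\Omega$, where $U=Y\setminus E$. Then $\ord_E\Omega=-(1-\delta)q-1$. On $R=H^0(U,\OO_U)$ put $\deg z=-\ord_E(z)/q$.

The sheaves $\OO_Y(kE)$ are Cohen--Macaulay, and $H^1(Y,(k-1)E)=0$ for $k\ge0$. So $\gr R$ is the section ring of the $\bQ$-divisor $E|_E$ on the normal variety $E$. In particular it is normal. Write $\bar z$ for the initial form of $z$.

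If $n=3$, let $x\in R\setminus\bC$ have the least possible degree $\alpha$, and let $y\in R\setminus\bC[x]$ have the least possible degree $\beta\ge\alpha$. By minimality and normality, $\bar x$ and $\bar y$ are algebraically independent. The general fibre of $x$ is irreducible, since otherwise $x$ would be a polynomial in a function of lower degree. If $n=2$, put $\alpha=0$, and let $y\in R\setminus\bC$ have the least possible degree $\beta$. Set
\[
s=\alpha+\delta,\qquad r=1-s,\qquad c=r+\beta,\qquad\sigma=s+\beta .
\]

Let $\pi\colon W\to Y$ be a log resolution on which these functions give morphisms to $\bP^1$. If $n=3$, let $S$ be a general fibre of $x$ and $\Omega_S=\Omega/dx$. If $n=2$, let $S=W$ and $\Omega_S=\Omega$. Put $D=\pi^*L|_S$ and $\nu=D^2$. The divisor $K_S+D$ is pseudo-effective.

Let $d$ be the number of components of a general fibre of $y|_S$, and let $C$ be one of them. Let $g$ be its genus, $\ell=D\cdot C$, $N=\#(C\cap\Supp D)\ge1$, and $\Omega_C=\Omega_S/dy$.
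\end{notation}

\begin{lem}\label{basic}
Keep Notation~\ref{setup}.
\begin{enumerate}
\item For $\kappa>0$, every section of $K_S+\up{\kappa D}$ is $z\Omega_S$ for some $z\in R$ with $\deg z<\kappa-r$. So $h^0(K_S+\up{cD})\le1$, and $h^0(K_S+\up{rD})=0$ if $r>0$.
\item $\Omega_C$ has no zeros or poles outside $D$, and $2g-2+N\le(\beta-r)\ell$.
\item $d\ell\le\beta\nu$. If $g=0$, then $\ell\ge2$.
\item If $r>0$, then $g\le1$ and $r\ell\le2-g$. If moreover $d\ge2$, then $g=0$ and $r\le\frac12$.
\item If $r>0$ and $g=1$, then $\beta\ge(N+1)r$ and $\nu\le1/(\beta r)$.
\item If $r>\frac12$ and $g=0$, then $\nu\le\ell^2/(r\ell-1)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $n=3$ and $S=\{x=x_0\}$. By Kawamata--Viehweg vanishing the section lifts to $K_W+S+\up{\kappa\pi^*L}$. The lift is $z\Omega/(x-x_0)$ with $z\in R$, and its order along $E$ gives $\deg z<\kappa-r$. For $n=2$ no lifting is needed. Functions of degree less than $\beta$ are constant on $S$.

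(2) We write the proof for $n=3$; for $n=2$ omit $x$. An exceptional divisor whose centre meets $U$ does not dominate the $(x,y)$-plane. So the first assertion follows from generic smoothness.

Let $u$ be a component of $\pi^*E$ meeting $C$. Near the generic point of its centre on $Y$, let $z$ be an equation of a multiple of $E$. Put $\Psi=d\log z\wedge dx\wedge dy$. Then $\Psi$ has a simple pole along $u$. Locally the function $\Psi/\Omega$ is regular off $E$. Its order along $E$ is at least $(1-\sigma)q$, because $\Psi/(xy)$ is a logarithmic form. As $E$ is $\bQ$-Cartier, we get $-1-\ord_u\Omega\ge(1-\sigma)u(L)$. Sum over the $N$ points and use $\sigma-1=\beta-r$.

(3) The polar divisor of $y$ is at most $\beta D$, and $(K_S+D)\cdot C\ge0$.

(4) Apply Lemma~\ref{sections} to $M=cD$. Since $\beta D-dC$ is numerically effective, $\tau\ge dc/\beta>d$ and $f(t)\ge(c-t\beta/d)\ell$. So $f(j)\ge r\ell$ for $j\le d$. Use (1) with $j=1$, and with $j=2$ if $d\ge2$.

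(5) The first inequality follows from (2) and $r\ell\le1$. For $M=cD$ we have $c/\beta\le\tau\le2$ and $f(1)\le1$. A supporting line at $1$ gives $f(t)\le1+m(1-t)$ with $0\le m\le\frac1{\tau-1}\le\frac\beta r$. So $\int f\le2$ if $m\le1$, and $\int f\le\frac{(1+m)^2}{2m}$ otherwise. Both are at most $\frac{c^2}{2\beta r}$.

(6) Take $M=rD$ and $w=r\ell\in(1,2]$. If $\tau\le1$, then $\int f\le w$. Otherwise $f(1)\le1$ by (1) and Lemma~\ref{sections}. So $f(t)\le\min\{w,1+m(1-t)\}$ with $m\ge w-1$, and $\int f\le w+\frac{w(2-w)}{2m}$. In both cases $M^2\le w^2/(w-1)$.
\end{proof}

The next statement is a form of the threshold $\frac16$ of \cite[Theorem~3.3]{JZ21}.

\begin{prop}\label{surface}
If a surface pair is $\gamma$-special, then $\gamma\ge\frac16$.
\end{prop}

\begin{proof}
Otherwise Lemma~\ref{curve}, Proposition~\ref{model} and Remark~\ref{cover} put us in Notation~\ref{setup} with $n=2$ and $\delta<\frac16$. Then $d=1$ and $g\le1$. The curve $E$ has multiplicity $\beta q$ in the fibre $y=\infty$, so this fibre has $a\le\delta/\beta$.

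If $g=0$, then $2\le\ell\le3$, and $\delta\ge\beta/\ell\ge(1-\delta-1/\ell)/\ell$ by Theorem~\ref{dirichlet} and Lemma~\ref{basic}(2). Thus $\delta\ge\frac{\ell-1}{\ell(\ell+1)}\ge\frac16$.

If $g=1$, then $\ell\le\frac65$, and the multiplicity of the fibre divides $N$. Corollary~\ref{usage} gives $\delta\ge\frac56(N+1)/(\max\{6,N\}+\frac35)>\frac16$.
\end{proof}

\subsection{The lattice inequality}

From now on let $n=3$, $\delta\le\frac1{32}$ and $V=L^3$. Let $S_Y=\pi(S)\equiv\alpha L$. The pair $(Y,E+S_Y)$ is not plt along $E\cap S_Y$. So if $s<1$, adjunction shows that the normalization of $S_Y$ is $s$-special. Proposition~\ref{surface} and Lemma~\ref{nine} give
\begin{equation}\label{hollow}
s\ge\tfrac16,\qquad \alpha\ge2\delta,\qquad c\ge1-\delta,\qquad \alpha V=\nu\le9/c^2 .
\end{equation}

Call $\epsilon\in(0,\frac12]$ \emph{admissible} if $A_{Y,E}(v)+\delta v(L)\ge e\epsilon$ whenever a divisorial valuation $v$ restricts to $e$ times a divisorial valuation of $\bC(x,y)$.

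To find admissible numbers, take the Stein factorization of $(x,y)$, whose finite part has degree $d$. Pass to smooth models on which $v$ and its restriction are divisors, and restrict to the preimage of a general curve in the base. We are then in the setting of Theorem~\ref{dirichlet}. So \emph{any lower bound for $a$ from Section~\ref{sec3} that is at most $\frac12$, divided by $d$, is admissible}. If $g=1$, the multiplicity $m$ of any fibre divides $N$.

\begin{thm}\label{lattice}
If $\epsilon$ is admissible, then
\[
\beta\ge(1+\epsilon)\alpha-\delta,\qquad \epsilon\beta\le s,\qquad\delta\ge\frac{\epsilon^2\alpha\beta}{\sigma}.
\]
\end{thm}

\begin{proof}
Let $m_1,m_2\ge0$ be coprime. Assume that $(m_1,m_2)=(1,1)$ or that $\beta\ge\alpha+\delta$. We claim that
\begin{equation}\label{claim}
\sigma\max\Big\{\frac{m_1}\alpha,\frac{m_2}\beta\Big\}-m_1-m_2\ge\epsilon .
\end{equation}
Let $w$ be the monomial valuation with $w(x)=-m_1$ and $w(y)=-m_2$. If $m_1/\alpha=m_2/\beta$, then $\ord_E$ restricts to a multiple of $w$, and \eqref{claim} is the admissibility condition for $\ord_E$. Suppose $m_1/\alpha>m_2/\beta$. Then $\beta>\alpha$.

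\smallskip
\textbf{Step 1.} There is an integer $p$ with $(\beta+\delta)/\alpha\le p<2\beta/\alpha$. Indeed, take $p=2$ if $\beta+\delta\le2\alpha$. Otherwise the interval has length at least $1$, as $\alpha\ge2\delta$. The quotient $\bar x^p/\bar y$ has degree less than $\beta$ and is not in $\bC[\bar x]$, so it is not in $\gr R$. Hence there is a curve $P\subset E$ with $\ord_P\bar y>p\ord_P\bar x$.

\smallskip
\textbf{Step 2.} At the generic point of $P$ the index one cover of $E$ is smooth. Take formal coordinates $z_1,z_2$ on it with $E=\{z_1=0\}$. Regard $\tilde x=z_1^{\alpha q}x$ and $\tilde y=z_1^{\beta q}y$ as power series in $z_2$ on the open unit disc over the field of Puiseux series in $z_1$. By Step~1 and Weierstrass preparation, in this disc
\[
\#\{\text{zeros of }\tilde y\}-p\,\#\{\text{zeros of }\tilde x\}\ge1 .
\]
When a disc is split into smaller ones, one of them inherits this inequality. So there is a zero $\zeta$ of $\tilde y$ such that it holds in every disc around $\zeta$.

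Let $v_t$ be the monomial valuation with $v_t(z_1)=1$ and $v_t(z_2-\zeta)=t$. For rational $t>0$ it restricts to a multiple of a divisorial valuation on $Y$, with $A_{Y,E}(v_t)=t$ and $v_t(L)=q$. Put $\xi_1(t)=-v_t(x)$ and $\xi_2(t)=-v_t(y)$. Then $\xi_1(0)=\alpha q$ and $\xi_2(0)=\beta q$. The slopes satisfy $\xi_1'\le0$ and $\xi_2'\le p\xi_1'-1$. Therefore
\begin{equation}\label{path}
A_{Y,E}(v_t)+\delta v_t(L)=t+\delta q\le\frac{\beta+\delta}{\alpha}\,\xi_1(t)-\xi_2(t).
\end{equation}

The function $m_1\xi_2-m_2\xi_1$ is positive at $0$ and has negative integer slopes. So it vanishes at a rational $t$. For this $t$ we have $(\xi_1,\xi_2)=e\,(m_1,m_2)$, and $e>0$ by \eqref{path}. The residue of $y^{m_1}/x^{m_2}$ at $v_t$ is not constant, because its value changes with $t$. Hence $v_t$ restricts to $ew$, and \eqref{path} gives \eqref{claim}.

If $m_1/\alpha<m_2/\beta$, then $\beta\ge\alpha+\delta$. Exchange $x$ and $y$ and take $p=1$, noting that $\bar y/\bar x\notin\gr R$. This proves the claim.

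\smallskip
\textbf{Step 3.} The vector $(1,1)$ gives the first inequality. If $\beta<\alpha+\delta$, the second is trivial, and the first gives $\delta\ge\epsilon\alpha/2$, which implies the third.

Let $\beta\ge\alpha+\delta$. The vector $(0,1)$ gives the second inequality. The forms $\sigma m_1/\alpha-m_1-m_2$ and $\sigma m_2/\beta-m_1-m_2$ have determinant $\sigma\delta/(\alpha\beta)$. If this is less than $\epsilon^2$, then by Minkowski's theorem both have absolute value less than $\epsilon$ at a primitive vector. Their difference shows that $m_1m_2\ge0$. After a change of sign this contradicts \eqref{claim}.
\end{proof}

\section{Proof of main results}\label{sec5}

\begin{thm}\label{key}
Keep Notation~\ref{setup} with $n=3$ and $\delta\le\frac1{32}$. If $V=L^3>1764\,\delta$, then $\beta>1$ and $V\le9/(1-\delta)^2$.
\end{thm}

Assume $V/\delta>1764$. By Theorem~\ref{lattice}, for admissible $\epsilon$,
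\begin{equation}\label{U}
\frac V\delta=\frac{\nu}{\alpha\delta}\le\frac{\nu\sigma}{\epsilon^2\alpha^2\beta},\qquad c\ge1+\epsilon\alpha-2\delta .
\end{equation}
We divide the proof into five cases, and show that the first four do not occur:
\begin{enumerate}
\item $g=0$ and $s\le\frac13$;
\item $g=0$ and $s>\frac13$;
\item $g\ge1$, $\beta\le1$ and $s<1$;
\item $g\ge1$, $\beta\le1$ and $s\ge1$;
\item $g\ge1$ and $\beta>1$.
\end{enumerate}

\subsection{The case $g=0$ and $s\le\frac13$}

Here $d=1$, and $b=1/\ell$ is admissible. Put $\eta=r-b$, so that $b+\eta+s=1$. Lemma~\ref{basic} and Theorem~\ref{lattice} give
\[
\tfrac13\le b\le\tfrac12,\qquad\eta\le b,\qquad\eta\le\beta\le s/b,\qquad\nu\le1/(b\eta).
\]
Put $\theta=b^2\beta/\sigma$. Then $\theta\le\delta/\alpha\le1$, so $\alpha\delta\ge s^2\theta/(1+\theta)^2$. Also $\theta\le b^2/(1+b)\le\frac16$. Therefore
\begin{equation}\label{Phi}
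\frac V\delta\le\Phi:=\frac1{b\eta s^2}\Big(\frac{1+s/\beta}{b^2}+\frac{13}6\Big).
\end{equation}
When $\beta$ is replaced by a positive affine function of $\eta$, the function $\Phi$ is convex in $(b,\eta)$. Indeed, it is then a positive combination of reciprocals of products of positive affine functions.

Suppose $\eta\le\frac13$. Replace $\beta$ by $\eta$. The point $(b,\eta)$ lies in the triangle with vertices $(\frac12,\frac13)$, $(\frac12,\frac16)$, $(\frac13,\frac13)$. There $\Phi$ equals $1764$, $1530$, $1633.5$. This is a contradiction.

Suppose $\eta>\frac13$. We claim that
\begin{equation}\label{extra}
\beta\ge\eta+b(3\eta-1)\quad\text{and}\quad\eta\le\tfrac38 .
\end{equation}
If $\beta\ge r$, the first inequality is clear. Moreover $1-r\ge b\beta\ge r^2/2$, so $\eta\le r/2<\frac38$.

Let $\beta<r$. By Lemma~\ref{basic}(2), $N=1$ and $\Omega_C=d\zeta$ for a coordinate $\zeta$ on $C\setminus\Supp D\cong\mathbb A^1$. For $\kappa>2b$ the form $\zeta\,d\zeta$ is a section of $K_C+\up{\kappa D}|_C$. It lifts to $K_S+C+\up{\kappa D}$ by vanishing. Multiplying by $y-y(C)$ gives a section of $K_S+\up{(\kappa+\beta)D}$. By Lemma~\ref{basic}(1) with $\kappa$ close to $2b$, we get $\zeta=z|_C$ for some $z\in R$ with
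\[
\deg z\le\beta':=\beta+b-\eta=c-2\eta .
\]
Since $\beta'\ell<2$, the function $z$ has degree one on a general fibre. So $(y,z)\colon S\dashrightarrow\bP^2$ is birational. Let $C'$ be the pullback of a general line to a resolution of this map. Then $K\cdot C'=-3$, and $\beta'\ge\beta$. Hence $3\le D\cdot C'\le\beta'\nu$. With $\nu\le1/(b\eta)$ this gives the first inequality of \eqref{extra}. With $\nu\le9/c^2$ it gives $6\eta\le3c-c^2\le\frac94$. This proves \eqref{extra}.

From \eqref{extra} we get $\beta\ge2\eta-\frac13$. Combining \eqref{extra} with $s\ge b\beta$ gives
\[
\tfrac23-\tfrac43b\ge(\eta-\tfrac13)(1+b+3b^2)\ge\tfrac53(\eta-\tfrac13).
\]
So $(b,\eta)$ lies in the quadrilateral with the following vertices, where $\Phi$ is evaluated at $\beta=2\eta-\frac13$.
\[
\begin{array}{c|cccc}
(b,\eta)&(\frac12,\frac13)&(\frac13,\frac13)&(\frac38,\frac38)&(\frac{43}{96},\frac38)\\[2pt]\hline
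\Phi&1764&1633.5&<1542&<1760
\end{array}
\]
This contradicts \eqref{Phi}.

\subsection{The case $g=0$ and $s>\frac13$}

Here $\alpha>0.302$. So \eqref{hollow} gives $V<31.8$, and $\delta<V/1764<0.0181$. The number $\epsilon=1/(d\ell)\ge1/(\beta\nu)$ is admissible. By \eqref{U} and \eqref{hollow},
\[
\frac V\delta\le\frac{\nu^3\beta\sigma}{\alpha^2}\le\frac{729\,\beta(s+\beta)}{\alpha^2(r+\beta)^6}.
\]
The last expression decreases in $\beta\ge\alpha$, because $c/\beta+c/\sigma<6$. Hence $V/\delta\le729(2+\delta/\alpha)/(1-\delta)^6<1680$, a contradiction.

\subsection{The case $g\ge1$, $\beta\le1$ and $s<1$}

By Lemma~\ref{basic} we have $g=d=1$, $\ell\le1/r$, $\beta\ge2r$ and $\nu\le1/(\beta r)$. So $r\le\frac12$. Then \eqref{hollow} gives $V<20.5$, hence $\delta<0.0117$. Now use \eqref{hollow} if $\alpha\ge0.8$, and $V\le1/(\alpha^2r)$ if $\alpha\le0.8$. We get $V<11.6$, so
\[
\delta<0.0066,\qquad\alpha>0.493,\qquad\ell\le\nu\le9/c^2<9.3 .
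\]
Lemma~\ref{basic}(2),(3) give
\begin{equation}\label{N}
N\le\frac{9\beta(\beta-r)}{(\beta+r)^2}\le\frac{9(1-r)}{(1+r)^2}<9 .
\end{equation}
Thus $\frac1{12}$ is admissible by Corollary~\ref{usage}(3), and $c\ge1+\frac{\alpha}{12}-2\delta$. If $\alpha\ge0.8$, this gives $\ell<8.12$. If $\alpha\le0.8$, the same bound follows from $\ell\le1/r$.

Suppose $N\ge7$. By \eqref{N}, $r<0.085$, so $\alpha>0.908$. Then $r\ge c-1>0.06$, and \eqref{N} forces $N=7$. By Corollary~\ref{usage}(3), $\epsilon=0.1014$ is admissible. So $c>1.0788$, $\nu<7.74$, and $\sigma/\beta<1.921$ by Theorem~\ref{lattice}. Now \eqref{U} gives $V/\delta<1755$.

Suppose $N\le6$. Then $\epsilon=0.11$ is admissible. So $\beta\ge1.096\,\alpha$, $\sigma/\beta<1.925$ and $V/\delta<160\,\nu/\alpha^2$. We have $r>0.993-\alpha$, and
\[
\frac{\nu}{\alpha^2}\le
\begin{cases}
9/(1.08\,\alpha)^2&\text{if }\alpha\ge0.85,\\
1/(1.096\,\alpha^3r)&\text{if }0.6\le\alpha\le0.85,\\
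1/(2\alpha^2r^2)&\text{if }0.493\le\alpha\le0.6 .
\end{cases}
\]
With $r$ replaced by $0.993-\alpha$, each bound is largest at an endpoint of its range, where it is less than $11$. So $V/\delta<1760$. Both subcases are contradictory.

\subsection{The case $g\ge1$, $\beta\le1$ and $s\ge1$}

Here $1-\delta\le\alpha\le\beta\le1$, so $d\ell<9.6$ and $V<10$. By Lemma~\ref{basic}(2), $d(2g-2+N)\le(1+\delta)d\ell<10$. By Corollary~\ref{usage}(2) we can choose $\mu\ge6$ with $d\mu\le54$. If $\ell>\mu$, then $d=1$, and we take $\mu=10$ instead. So $\frac1{60}$ is admissible by Corollary~\ref{usage}(1). Theorem~\ref{lattice} gives $2\delta\ge\beta-\alpha+\delta\ge\alpha/60$. Hence $1764\,\delta>14>V$, a contradiction.

\subsection{The case $g\ge1$ and $\beta>1$}

If $\alpha\ge\frac12$, then $c\ge\max\{1,2-\alpha\}-\delta$ gives $c^2\alpha\ge(1-\delta)^2$. So $V\le9/(1-\delta)^2$ by \eqref{hollow}. If $\alpha<\frac12$, then $g=1$ and $V\le1/(2\alpha r^2)<6$, by Lemma~\ref{basic}(5) and $s\ge\frac16$. This completes the proof of Theorem~\ref{key}. \qed

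\begin{proof}[Proof of Theorem~\ref{thm3}]
By Lemma~\ref{curve} and Proposition~\ref{surface}, Proposition~\ref{model} applies to every rational $\delta\in(\gamma,\frac1{32})$. Use Remark~\ref{cover} and Theorem~\ref{key}, and let $\delta\to\gamma$.
\end{proof}

\subsection{Reduction to Picard number one}

In the setting of Lemma~\ref{leaf}, Lemma~\ref{curve} and Proposition~\ref{surface} give
\begin{equation}\label{tails}
\lambda_{j+1}+\dots+\lambda_k\ge\gamma_j\qquad(j<k,\ j\le2).
\end{equation}
This is immediate when $\lambda_j>\lambda_{j+1}$. If $\lambda_1=\lambda_2$, then $\lambda_1\le\frac12$. If $\lambda_2=\lambda_3$, then $\lambda_1+\lambda_2\le\frac34$. (For $j=1$ compare \cite{JLL}, and for Gorenstein $4$-folds \cite{BY}.)

\begin{prop}\label{rank}
Let $X$ be a $\bQ$-factorial canonical weak $\bQ$-Fano $4$-fold with $(-K_X)^4>2110$. Then $X$ has a birational contraction to a $\bQ$-factorial canonical Fano $4$-fold of Picard number one.
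\end{prop}

\begin{proof}
By \cite{BCHM}, $X$ is a Mori dream space. Each facet of its effective cone comes from a birational contraction $X\dashrightarrow Y_i$ and a Mori fibre space $Y_i\to T_i$. Pushing forward a general $\bQ$-complement of $X$ shows that $Y_i$ is canonical. Suppose that all fibre dimensions $k_i$ are at most $3$.

Let $\Gamma_i$ be as in Lemma~\ref{leaf}. Its general curves lie in the locus where $X$ and $Y_i$ are isomorphic. Let $\cT_i\subset T_X$ be the foliation by the fibres. For a saturated subsheaf $\cF\subsetneq T_X$ put $d_i=c_1(T_X/\cF)\cdot\Gamma_i$. Since $T_X/\cT_i$ is trivial along a general fibre, one of the following holds.
\begin{itemize}
\item[(a)] $\cT_i\not\subset\cF$. Then $d_i\ge\gamma_j$ with $j=\rk(\cF\cap\cT_i)$, by \eqref{tails}.
\item[(b)] $\cT_i\subset\cF$ and $[\cT_i,\cF]\subset\cF$. Then $d_i=0$.
\item[(c)] $\cT_i\subset\cF$, and $\det(T_X/\cF)$ has two independent sections on a general fibre. Then $d_i>0$. If $k_i\le2$, then $d_i\ge1/(2k_i)$ by Proposition~\ref{known}(2).
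\end{itemize}

No foliation $\cF\ne T_X$ contains all the $\cT_i$. Otherwise $\det(T_X/\cF)$ would be torsion by (b). A quasi-\'etale cover of $X$ would then carry a non-zero reflexive form of positive degree, which is impossible on a klt weak $\bQ$-Fano variety \cite{GKKP}.

So we can choose $\cT_1,\dots,\cT_p$ which together generate $T_X$ as a foliation, such that $k_1$ is maximal and no $\cT_i$ lies in the foliation generated by its predecessors. Then $2\le p\le5-k_1$, and (b) cannot hold for all $i\le p$. If $k_1\ge2$, give $\Gamma_1$ weight $\frac12$ and divide the remaining weight $\frac12$ equally among $\Gamma_2,\dots,\Gamma_p$. If $k_1=1$, give each of them weight $1/p$. Let $\Gamma$ be the weighted sum, and $\bar d=c_1(T_X/\cF)\cdot\Gamma$.

\emph{Rank $\cF=1$.} If (a) holds for all $i$, then $\bar d\ge\frac12$. Otherwise $\cF=\cT_i$ for one $i$, and the indices $j$ with $d_j\ge1$ have total weight at least $\frac12$. So again $\bar d\ge\frac12$.

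\emph{Rank $\cF=2$.} If $k_1=3$, then either $d_1\ge\frac12$, or $\cF\subset\cT_1$ and $d_1,d_2\ge\frac16$. So $\bar d\ge\frac16$. If $k_1=2$, then either $d_1\ge\frac12$, or $\cF=\cT_1$ and $d_i\ge\frac12$ for $i\ge2$. If $k_1=1$, then either some $d_i\ge1$, or $p=2$ and some $d_i\ge\frac12$. So $\bar d\ge\frac14$ when $k_1\le2$.

\emph{Rank $\cF=3$.} If $k_1=3$, then (a) holds for some $i$, so $\bar d\ge\frac1{12}$. If $k_1\le2$, then some $d_i\ge\frac14$, so $\bar d\ge\frac1{16}$.

Thus the slopes of $T_X$ are majorized by $(\frac12,\frac13,\frac1{12},\frac1{12})$ or by $(\frac12,\frac14,\frac3{16},\frac1{16})$. Their product is at least $\frac1{864}$. Lemma~\ref{jet} gives $(-K_X)^4<2110$, a contradiction.
\end{proof}

\subsection{Proof of Theorems~\ref{thm1} and~\ref{thm2}}

Assume $(-K_X)^4>3528$. A birational contraction does not decrease the spaces $H^0(-mK)$. So by a small $\bQ$-factorialization and Proposition~\ref{rank}, we may assume that $X$ is $\bQ$-factorial with $\rho(X)=1$.

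Let $\lambda_i$ be the slopes of $T_X$. If $\lambda_4\ge\frac1{32}$, then by \eqref{tails} they are majorized by $(\frac12,\frac13,\frac{13}{96},\frac1{32})$. Lemma~\ref{jet} would then give $(-K_X)^4<3462$. So $\lambda_4<\frac1{32}<\lambda_3$, as in \cite{BY}.

By Lemma~\ref{leaf}, the Harder--Narasimhan term $\cF$ of rank $3$ is given by a pencil $|F|$. The normalization $Z$ of a general member, with $L_Z=-K_X|_Z$, is $\lambda_4$-special. Write $-K_X\equiv\omega F$. The pencil defines a section of $\Omega^{[1]}_X(2F)$ with kernel $\cF$, so $\lambda_4\le2/\omega$. Hence
\begin{equation}\label{final}
(-K_X)^4=\omega L_Z^3,\qquad L_Z^3>3528/\omega\ge1764\,\lambda_4 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Choose a rational $\delta\in(\lambda_4,\frac1{32})$ with $L_Z^3>1764\,\delta$. Let $(Y,E,L)$ be given by Proposition~\ref{model}. As $\dim\varphi_{-1}(X)\ge3$, the restriction of $|-K_X|$ to $Z$ has image of dimension at least $2$. Since $L_Z\preceq L$, the transform of its movable part on $Y$ is numerically $tL$ with $t\le1$.

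On the cover of Remark~\ref{cover}, this linear system is a space of functions of degree at most $1$. They do not all lie in $\bC[x]$. So $\beta\le1$, contradicting Theorem~\ref{key}.
\end{proof}

\begin{lem}\label{crude}
Let $Y$ be a projective $\bQ$-factorial klt $3$-fold and $\omega>1$. Let $B\ge0$ be a big $\bQ$-divisor whose non-zero coefficients are at least $\omega/13$. Suppose that $-K_Y-(1-\frac1\omega)B$ is numerically equivalent to an effective $\bQ$-divisor, and that $A_Y(v)+v(B)/\omega\ge1$ for all divisorial $v$. Then $\omega\le859$.
\end{lem}

\begin{proof}
Extract exactly the divisors with $A_Y(v)\le\frac{12}{13}$. They satisfy $v(B)\ge\omega/13$. The resulting $3$-fold is canonical by Proposition~\ref{known}(3). A $K$-MMP ends with a canonical Mori fibre space. Some component $B_0$ of the pullback of $B$ survives and is horizontal, because $B$ is big.

On a general fibre, $-K\equiv tB_0$ with $t\ge(\omega-1)/13$. If the fibre has dimension at most $2$, then $t\le9$. Otherwise $t\le66$ by Proposition~\ref{known}(4). So $\omega\le13\cdot66+1$.
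\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
By \eqref{final} and Theorem~\ref{thm3}, $L_Z^3\le9/(1-\lambda_4)^2<9.6$. So $\lambda_4<9.6/1764$, which gives $L_Z^3<9.1$ and $\omega>387$.

Write $(K_X+F)|_Z=K_Z+\Delta$ with $\Delta\ge0$. Put $B=\omega F'|_Z\equiv L_Z$ for another general member $F'$. On a resolution of the pencil the transforms of $F$ and $F'$ are disjoint, and the relative canonical divisor is effective. Adjunction therefore gives
\[
A_{Z,\Delta}(v)+v(B)/\omega\ge1\quad\text{for all divisorial }v .
\]
In particular $\Delta\le B/\omega$. The pair $(X,F+F')$ is not plt along $F\cap F'$. So every component of $B$ has coefficient at least $1$ in $\Delta+B/\omega$, hence at least $\omega/2$ in $B$.

If $(Z,\Delta)$ is klt, apply Lemma~\ref{crude} to a small $\bQ$-factorialization of $Z$. Otherwise $(Z,L_Z)$ is $\frac1\omega$-special. For rational $\delta$ slightly larger than $1/\omega$, apply Lemma~\ref{crude} to the model of Proposition~\ref{model}, with $B=L$ and with $1/\delta$ in place of $\omega$. In both cases $\omega\le859$. Finally,
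\[
(-K_X)^4\le\frac{9\,\omega}{(1-2/\omega)^2}<7800 .\qedhere
\]
\end{proof}

\end{document}
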